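\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{prop}{Proposition}
\newcommand{\G}{\mathcal G}
\newcommand{\Ex}{\mathbb E}
\newcommand{\kk}{\mathsf k}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\begin{document}

\begin{center}
{\Large \bf Large gap asymptotics of hard and soft edge spacing generating functions for all $\beta>0$}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quote}\small
The generating function for the number of eigenvalues in an interval has Painlev\'e transcendent evaluations for $\beta=1,2,4$. For every $\beta>0$ we obtain its complete expansion for long intervals, at the soft edge, at the hard edge and in the bulk, for all complex values $\xi\ne1$ of the generating function parameter. The amplitudes in the expansion are evaluated as products of gamma functions. This gives the constant terms of all cumulants of the eigenvalue count, precise asymptotics of the spacing probabilities, and a general $\beta$ form of Slepian's formula for the eigenvalues of the sine kernel.
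\end{quote}

\section{Introduction}
\subsection{Background}
For $\beta>0$ put $\tau=\beta/2$, and consider the eigenvalue probability density function proportional to
\begin{equation}\label{pdf}
\prod_{l=1}^N g(x_l)\prod_{1\le j<k\le N}|x_k-x_j|^\beta .
\end{equation}
The weight $g(x)=e^{-\tau x^2/2}$ gives the Gaussian ensemble. The weight $g(x)=x^ae^{-\tau x}$ on $x>0$, with $a>-1$, gives the Laguerre ensemble. In the circular ensemble the $x_l$ lie on the unit circle and $g=1$. Let $E(n;J)$ be the probability that the interval $J$ holds exactly $n$ eigenvalues. The spacing distributions are determined by
\begin{equation}\label{gf}
E(J;\xi)=\sum_{n=0}^\infty(1-\xi)^nE(n;J).
\end{equation}
For $0<\xi<1$ this is also the probability that $J$ is empty when each eigenvalue is retained independently with probability $\xi$.

For $\beta=2$ the scaled limits of (\ref{gf}) are Fredholm determinants, and can be written in terms of Painlev\'e transcendents. Dieng \cite{Di} and Forrester \cite{Fo06} showed that the same transcendents determine the edge limits for $\beta=1$ and $4$. A principal use of such evaluations is to find the behaviour of (\ref{gf}) for a long interval. This is a connection problem, whose hardest part is the multiplicative constant. Our objective is to solve it for all $\beta>0$ and all $\xi\neq1$. The point $\xi=1$ belongs to a different asymptotic regime and is not considered.

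Write $1-\xi=e^{2\pi i\omega}$, so that $\omega\in\mathbb C$ is determined up to an integer, and define
\begin{equation}\label{G}
\G(\omega)=\lim_{N\to\infty}N^{\omega^2/\tau}\prod_{j=0}^{N-1}
\frac{\Gamma(1+j\tau)^2}{\Gamma(1+j\tau+\omega)\,\Gamma(1+j\tau-\omega)} .
\end{equation}
The logarithm of the $j$th factor is $-\omega^2/(j\tau)+O(j^{-2})$. Hence $\G$ is an even entire function, whose zeros are real and of modulus at least $1$. In terms of the Barnes function, $\G(\omega)=G(1+\omega)G(1-\omega)$ for $\beta=2$, and $\G(\omega)^2=G(1+2\omega)G(1-2\omega)/\cos\pi\omega$ for $\beta=1$.

Our results have a common form. Given $m\in\{1,2\}$ and functions $\Omega,\ell,\bar n$ of a parameter $s$, put
\begin{equation}\label{T}
T(\mu)=\G(\mu)^m\,e^{2\pi i\mu\bar n}\,\ell^{-m\mu^2/\tau}.
\end{equation}
We say that $E(J;\xi)$ \emph{has the expansion with data} $(m,\Omega,\ell,\bar n)$ if there are polynomials $p_0=1,p_1,p_2,\dots$ with the following property. For each $R>0$ and each compact set of $\omega$ there are $k_0,j_0$ such that, uniformly on that set as $s\to\infty$,
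\begin{equation}\label{exp}
E(J;\xi)=\sum_{|k|\le k_0}T(\omega+k)\sum_{j=0}^{j_0}\frac{p_j(\omega+k)}{\Omega^{j}}
+O\big(|e^{i\omega\Omega}|\,\Omega^{-R}\big).
\end{equation}
For $\xi\notin[1,\infty)$ one may take $|\Re\omega|<1/2$, and then $T(\omega)$ is the leading term. For $\xi>1$ two terms compete.

\subsection{The soft edge}
Let $E_\beta^{\rm soft}((-s,\infty);\xi)$ be the $N\to\infty$ limit of (\ref{gf}) for the Gaussian ensemble with $J=(2\sqrt N-sN^{-1/6},\infty)$.

\begin{thm}\label{t1}
For every $\beta>0$, $E_\beta^{\rm soft}((-s,\infty);\xi)$ has the expansion with data
$$
m=1,\qquad \Omega=\tfrac43s^{3/2},\qquad \ell=8s^{3/2},\qquad
\bar n=\frac{2}{3\pi}s^{3/2}+\frac{1}{2\beta}-\frac14 .
$$
In particular, for $\xi\notin[1,\infty)$,
\begin{equation}\label{soft}
E_\beta^{\rm soft}((-s,\infty);\xi)\sim
\G(\omega)\,(8s^{3/2})^{-2\omega^2/\beta}\,(1-\xi)^{\frac2{3\pi}s^{3/2}+\frac1{2\beta}-\frac14}.
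\end{equation}
\end{thm}

For $\beta=2$, (\ref{soft}) was conjectured in \cite{BCI}. For $\beta=1,2,4$ and $0\le\xi<1$ it was proved by Bothner and Buckingham \cite{BB}, starting from the Painlev\'e evaluations. (For $\beta=4$ our edge variables differ from the traditional ones by a constant factor.) Our proof also gives a finite $N$ formula, whose $\beta=2$ case in the bulk is due to Its and Krasovsky \cite{IK}.

\begin{thm}\label{t2}
Fix $\beta>0$ and $\xi<1$, and take $\omega$ imaginary. Let $\vartheta\in(0,\pi)$ vary with $N$ so that $N\sin^3\vartheta\to\infty$. Then in the Gaussian ensemble
$$
E\big((2\sqrt N\cos\vartheta,\infty);\xi\big)\sim
\G(\omega)\,(8N\sin^3\vartheta)^{-2\omega^2/\beta}\,
(1-\xi)^{\frac N\pi(\vartheta-\sin\vartheta\cos\vartheta)+(\frac2\beta-1)(\frac14-\frac\vartheta{2\pi})}.
$$
\end{thm}

\subsection{The hard edge and the bulk}
Let $E_\beta^{\rm hard}((0,s);a;\xi)$ be the limit of (\ref{gf}) for the Laguerre ensemble with $J=(0,s/4N)$. Let $E_\beta^{\rm bulk}((0,s);\xi)$ be the limit for the circular ensemble with $J$ an arc of length $2\pi s/N$. The latter refers to the Sine$_\beta$ process, which we always take with unit density.

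\begin{thm}\label{t3}
For every $\beta>0$ and $a>-1$, $E_\beta^{\rm hard}((0,s);a;\xi)$ has the expansion with data
$$
m=1,\qquad\Omega=2\sqrt s,\qquad \ell=4\sqrt s,\qquad
\bar n=\frac{\sqrt s}\pi-\frac{2a+1}{2\beta}+\frac14 ,
$$
and $E_\beta^{\rm bulk}((0,s);\xi)$ has the expansion with data
$$
m=2,\qquad \Omega=\ell=2\pi s,\qquad \bar n=s .
$$
\end{thm}

For $\beta=2$ the leading terms are known from \cite{BIP} at the hard edge and \cite{BW} in the bulk. For general $\beta$ the leading bulk term is the one predicted by the generalized Fisher--Hartwig conjecture of Forrester and Frankel \cite{FF}. The sum over $k$ is the analogue of the Basor--Tracy sum for Toeplitz determinants \cite{BT,DIK}, and of the Fourier series for Painlev\'e tau functions \cite{LNR}. Earlier rigorous results in this direction for general $\beta$ include central limit theorems \cite{Ki,KVV,Ho,BMP} and logarithmic asymptotics of Laplace transforms \cite{BSZ}. These do not determine the amplitude $\G$.

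In the following corollaries $J$ is any of the three intervals of Theorems \ref{t1} and \ref{t3}, and $\sigma^2=m\log\ell/(\pi^2\beta)$.

\begin{cor}\label{c1}
Let $\psi=\Gamma'/\Gamma$. As $s\to\infty$, the number of eigenvalues in $J$ has mean $\bar n+o(1)$ and variance
$$
\sigma^2+\frac m{2\pi^2}\lim_{N\to\infty}\Big(\sum_{j=0}^{N-1}\psi'(1+j\tau)-\frac{\log N}\tau\Big)+o(1).
$$
For $r\ge2$ its cumulant of order $2r-1$ tends to zero, and that of order $2r$ tends to
$$
2m(-1)^{r+1}(2\pi)^{-2r}\sum_{j\ge0}\psi^{(2r-1)}(1+j\tau).
$$
\end{cor}

\begin{cor}\label{c2}
For each $C$, uniformly for $|n-\bar n|\le C\log s$,
$$
E(n;J)=\frac{e^{-(n-\bar n)^2/2\sigma^2}}{\sqrt{2\pi\sigma^2}}\,
\G\Big(\frac{n-\bar n}{2\pi i\sigma^2}\Big)^m\Big(1+O\Big(\frac1{\log s}\Big)\Big).
$$
\end{cor}

\begin{cor}\label{c3}
In any compact subset of $\mathbb C\setminus\{1\}$, for $s$ large, the zeros of $E(J;\xi)$ are simple and of the form $\xi=1+e^{-2\pi y}$ with $y$ real. Up to errors $O(s^{-c})$ for some $c>0$, these $y$ are the solutions of
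\begin{equation}\label{slep}
\pi\bar n-2\pi^2\sigma^2y+m\arg\G(\tfrac12+iy)\in\pi(\mathbb Z+\tfrac12),
\end{equation}
with one zero for each solution.
\end{cor}

Cumulant formulas of the type in Corollary \ref{c1} were conjectured in \cite{SLMS}. Corollary \ref{c2} sharpens the local central limit theorem anticipated in \cite{FL}. For $\beta=2$ the zeros are the reciprocals of the eigenvalues of the correlation kernel on $J$, and in the bulk (\ref{slep}) is then Slepian's formula \cite{Sl}.

The proof has two parts. In Section 2 we find the amplitude for real $\xi<1$ from the loop equations. In Section 3 we use the diffusion descriptions of the limiting processes to obtain (\ref{exp}) with an amplitude which is entire in $\omega$, and so is determined by Section 2. The corollaries are deduced in Section 4.

\section{The amplitude}
In this section $\nu=2\pi i\omega$ is real and fixed, and $\gamma=\nu^2/(4\pi^2\tau)=-\omega^2/\tau$. Constants $c,C$ depend only on $\beta,a,\nu$ unless otherwise stated.

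The step function which counts eigenvalues will be replaced by a sawtooth of width $\eta$. When $\eta$ is a bounded number of mean spacings, the resulting average depends only on the Sine$_\beta$ process. The loop equations control the passage from there to $\eta=\infty$. The one unknown constant is then fixed by the Morris integral.

The use of loop equations for Laplace transforms goes back to Johansson \cite{Jo}; see also \cite{BMP,BSZ}. Localizing a singularity in order to compare it with an exactly solvable case is in the spirit of the $\beta=2$ work \cite{BF}.

\subsection{A local law}
We treat three configurations of $M$ points $y$ together.
\begin{itemize}
\item[(G)] The $M=N$ Gaussian eigenvalues.
\item[(L)] The $M=2N$ points $\pm\sqrt{2x_l}$, where the $x_l$ are the Laguerre eigenvalues.
\item[(C)] The $M=N$ angles of the circular ensemble.
\end{itemize}
For $\Im z>0$ put
$$
\begin{array}{llll}
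\kk(z)=1/z,& V(z)=z/2,& S(z)=\tfrac12(z^2-4M)^{1/2}&\text{in (G), (L)},\\[2pt]
\kk(z)=\tfrac12\cot(z/2),& V(z)=0,& S(z)=iN/2&\text{in (C)},
\end{array}
$$
with $\Im S>0$. The equilibrium density is $\rho(x)=\Im S(x+i0)/\pi$. Let
$$
W(z)=\sum_y\kk(z-y),\qquad W_0(z)=\int\kk(z-y)\rho(y)\,dy=V(z)-S(z),\qquad\delta=W-W_0,
$$
extended to $\Im z<0$ by conjugation.

Let $\mathcal D_z$ be the derivative along the vector field which gives each point $y$ the velocity $\kk(z-y)$ in (G) and (C), and $\kk(z-y)-\kk(z+y)$ in (L). Put $b=2a+1-\tau$ in (L), and $b=0$ otherwise. For a smooth function $F$ of the configuration, bounded with its gradient, integration by parts gives the loop equation
\begin{equation}\label{loop}
\Ex\Big[F\Big(\tau P+(\tau-1)W'(z)+\frac{bW(z)}z\Big)+\mathcal D_zF\Big]=0,
\qquad P=(W-V)^2-S^2=\delta(\delta-2S).
\end{equation}
In (L) one writes the density as $\prod_{y<y'}|y-y'|^\tau\prod_{y>0}y^be^{-\tau y^2/2}$. There is no boundary term at the origin, because the velocity vanishes there.

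The next bound is obtained by the moment method of Bourgade, Mody and Pain \cite{BMP}, who proved it in case (G). Write $\hat\eta=\eta$ on the line and $\hat\eta=2\sinh(\eta/2)$ on the circle.

\begin{prop}\label{p1}
Let $z=x+i\eta$ with $\eta>0$. In (G) and (L) suppose $|x|\le2\sqrt M+\eta$. Then for all $q\ge1$ one has $\|\delta(z)\|_{L^q}\le C\sqrt q/\hat\eta$.
\end{prop}

\noindent{\it Proof.}\quad Put $r=|S(z)|$. By the hypothesis $\Im S\ge cr$, and on the line also $r\ge\eta/2$. Since $\Im W<0\le\Im V$, we have $|\Im W|\le|W-V|\le r+|P|^{1/2}$. From $|\kk'(z-y)|\le|\Im\kk(z-y)|/\eta$, where $\eta$ may be replaced by $\sinh\eta$ on the circle, we get
$$
|W'(z)|\le\frac{|\Im W|}{\hat\eta},\qquad
|\mathcal D_zW(z)|+|\mathcal D_zW(\bar z)|\le\frac{C|\Im W|}{\hat\eta^2}.
$$
On the line also $|W/z|\le(|W-V|+r)/\eta$.

Take $F=P^{q-1}\bar P^q$ in (\ref{loop}), with $q$ an integer. By H\"older's inequality, $p=\|P\|_{L^{2q}}$ satisfies
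$$
p^2\le\frac{Cp(r+\sqrt p)}{\hat\eta}+\frac{Cq(r^2+p)}{\hat\eta^2},
\qquad\text{so}\qquad p\le C\Big(\frac{\sqrt q\,r}{\hat\eta}+\frac q{\hat\eta^2}\Big).
$$
Finally $|\delta-2S|=|W-V-S|\ge\Im S\ge cr$, and $|\delta-2S|\ge|\delta|-2r$. Hence $|\delta|(r+|\delta|)\le C|P|$, and $\|\delta\|_{L^{2q}}\le C\min(p/r,\sqrt p)\le C\sqrt q/\hat\eta$. \hfill$\square$

\subsection{Widening a sawtooth}
Define
\begin{equation}\label{X}
X_{x,\eta}=-\frac\nu\pi\int_0^\eta\Re\delta(x+it)\,dt .
\end{equation}
This is the linear statistic of $(\nu/\pi)\arctan(\eta/(y-x))$, less its integral against $\rho$. On the circle the statistic is taken over the periodic extension of the configuration. Thus
$$
X_{x,\infty}=\nu\Big(\#\{y>x\}-\int_x^\infty\rho\Big)\ \text{ on the line},\qquad
X_{x,\infty}=\frac\nu\pi\sum_y\Im\log(1-e^{i(x-y)})\ \text{ on the circle}.
$$
We need four cases.
$$
\begin{array}{c|c|c|c|c|c}
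&X&\text{range of }x&d&m&\epsilon\\ \hline
{\rm G}&X_{x,\eta}&|x|<2\sqrt N&2\sqrt N-|x|&1&0\\
{\rm L}&X_{x,\eta}&0<x\le\sqrt M&x&1&1\\
{\rm C1}&X_{x,\eta}&\text{any}&1&1&0\\
{\rm C2}&X_{x,\eta}-X_{-x,\eta}&0<x\le1&x&2&1
\end{array}
$$
The quantity $\Lambda=\rho(x)d$ is of the order of the number of points between $x$ and the nearest edge or other jump. Put $u(x,\eta)=\log\Ex\,e^X$, and let $\langle\cdot\rangle$ denote the average with weight $e^{X-u}$. Throughout, $z=x+i\eta$ and $\rho=\rho(x)$.

On the line put $H(z,w)=\log(1-W_0(z)W_0(w)/M)$. On the circle put $H(z,w)=0$ for $w$ in the upper half plane, and $H(z,w)=\log(1-e^{i(z-w)})$ for $w$ in the lower half plane. The function
$$
h(z,w)=\Re\big[H(z,w)-H(z,\bar w)-\epsilon H(z,-\bar w)+\epsilon H(z,-w)\big]
$$
of two points in the upper half plane is symmetric. Define
\begin{equation}\label{I}
I(x,\eta)=m\gamma\big[2h(z,x+i0)-h(z,z)\big]-\frac\nu{2\pi\tau}\Im\big[(\tau-1)H(z,z)+bH(z,-z)\big].
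\end{equation}
This tends to zero as $\eta\to\infty$.

\begin{prop}\label{p2}
Suppose $\Lambda\ge1$ and $\eta\rho\ge1$, and put $Q=\log^2(e\eta\rho)$. Then
\begin{equation}\label{subg}
\|X\|_{L^q}\le C\sqrt{qQ}\qquad(q\ge1),
\end{equation}
and
\begin{equation}\label{pde}
\partial_\eta u=-\partial_\eta I+v\,\partial_xu+O\Big(\frac Q{\rho\eta^2}\Big).
\end{equation}
Here $v(x,\eta)$ is real and smooth, and
\begin{equation}\label{bds}
|v|\le\frac C{\rho\eta(1+\eta/d)^{1/2}},\qquad|\partial_x\partial_\eta I|\le\frac C{d\,\eta}.
\end{equation}
\end{prop}

\noindent{\it Proof.}\quad \emph{Weighted moments.} The function $\arctan(\eta/t)$ differs from $\eta t/(t^2+\eta^2)$ by at most $C\eta^2/(t^2+\eta^2)$. Therefore
$$
|X_{x,\eta}|\le C\eta\big(|\delta(z)|+|\Im W(z)|+|\Im W_0(z)|\big).
$$
For $\eta\le d$ we have $|\Im W_0|\le|S|\le C\rho$. So at $\eta=1/\rho$ the right hand side is at most $C(1+\eta|\delta(z)|)$. Applying Proposition \ref{p1} to this, and to the rest of the integral (\ref{X}), gives (\ref{subg}).

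It follows that $|u|$ and $\log\Ex e^{2X}$ are at most $CQ$. Jensen's inequality gives, for any $Y$,
$$
\langle Y\rangle\le\log\Ex e^Y+\langle X\rangle-u\le\log\Ex e^Y+\log\Ex e^{2X}-2u .
$$
Take $Y$ to be a small multiple of $|\delta(w)|^2$, normalized as in Proposition \ref{p1}. We find that the bound of that proposition on $\Ex|\delta(w)|^2$ holds for $\langle|\delta(w)|^2\rangle$ with an extra factor $CQ$.

Write $F[z,w]=(F(z)-F(w))\kk(z-w)$, with $F[z,z]=F'(z)$. Then
\begin{equation}\label{err}
\big\langle|\delta(z)|^2+|\delta(z)/\eta|+|\kk(z\pm x)\delta(z)|+|\delta[z,w]|\big\rangle\le CQ/\eta^2
\end{equation}
for $w=z,\bar z$, and when $\epsilon=1$ also for $w=-z,-\bar z$. Here $\delta'$ is bounded by Cauchy's formula on discs of radius $\eta/2$, and $|\delta[z,-\bar z]|$ by the mean of $|\delta'|$ on the segment from $-\bar z$ to $z$.

\smallskip
\emph{The loop equation.} Use (\ref{loop}) with $F=e^X$. This function jumps when a point crosses $x$. After division by $e^u$, the integration by parts therefore produces a surface integral $\mathcal J$, multiplied by the velocity at $x$. The same integral arises on differentiating $u$ with respect to $x$:
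$$
\frac1m\,\partial_xu=-\mathcal J+\nu\rho-\frac\nu\pi\Im\langle\delta(z)\rangle .
$$
In case C2 we have used the invariance of $X$ under $y\mapsto-y$. This also shows that the surface integral at $-x$ is $-\mathcal J$.

Away from the jump, the test function in (\ref{X}) has derivative $(\nu/\pi)\Im\kk(z-y)$. Also $\sum_y\kk(z-y)\kk(w-y)=-W[z,w]$, apart from a constant on the circle which cancels between $w$ and $\bar w$. Furthermore $2\pi i\rho\,\kk(z-x)=W_0[z,x+i0]-W_0[z,x-i0]$. In case L the second term of the velocity has the same effect as the second sawtooth in case C2. Replacing $W$ by $W_0$ with the aid of (\ref{err}), we obtain
\begin{align}\label{del}
2\tau S(z)\langle\delta(z)\rangle={}&(\tau-1)W_0'(z)+\frac{bW_0(z)}z+\frac\nu{2\pi i}\big(\Theta(x)-\epsilon\,\Theta(-x)\big)\nonumber\\
&-\big(\kk(z-x)-\epsilon\,\kk(z+x)\big)\frac{\partial_xu}m+O\Big(\frac Q{\eta^2}\Big),
\end{align}
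where
$$
\Theta(t)=W_0[z,t+i0]-W_0[z,t-i0]-W_0[z,t+i\eta]+W_0[z,t-i\eta].
$$

On the line write $z=\sqrt M(\zeta+1/\zeta)$ with $|\zeta|>1$. Then $W_0=\sqrt M/\zeta$ and $dz=2S\,d\zeta/\zeta$, from which
$$
\frac{W_0[z,w]}{2S(z)}=-\partial_zH(z,w),\qquad
\frac{W_0'}S=-\frac d{dz}H(z,z),\qquad
\frac{W_0}{zS}=-\frac d{dz}H(z,-z).
$$
On the circle the first identity holds up to a constant which cancels in $\Theta$, and the other two terms are absent from (\ref{del}). Now $\partial_\eta u=-(m\nu/\pi)\Re\langle\delta(z)\rangle$ and $|S(z)|\ge\pi\rho$. Substituting (\ref{del}) and using the symmetry of $h$ gives (\ref{pde}), with
$$
v=\frac\nu{2\pi\tau}\Re\frac{\kk(z-x)-\epsilon\,\kk(z+x)}{S(z)} .
$$
In case C1 we have $\partial_xu=0$, and we take $v=0$ instead.

\smallskip
\emph{The bounds (\ref{bds}).} In case G the bound on $v$ follows from $|S(z)|\ge c\rho(1+\eta/d)^{1/2}$. In cases L and C2 it follows from $|\kk(z-x)-\kk(z+x)|\le C/(\eta(1+\eta/d))$.

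Next, $\partial_\eta I$ is the real part of a linear combination of $\rho\,\kk(z\pm x)/S(z)$ and $W_0[z,w]/S(z)$, with $w$ as in (\ref{err}). The term with $\kk(z+x)$ occurs only when $\epsilon=1$, and $W_0(z)/z=W_0[z,-z]$ on the line. On the circle these terms depend on $x$ only through $\kk(2x+i\eta)$ and $\kk(2x+2i\eta)$, whose derivatives are $O(1/(d\eta))$. On the line use $W_0=z/2-S$, $|S|\ge\max(\eta/2,\pi\rho)$, $|\rho'|\le C\rho/d$, and $|S^{(j)}|\le C|S|/\max(d,\eta)^j$ for $j=1,2$. For $w=-\bar z$ first write $W_0[z,w]$ as the mean of $W_0'$ over the segment joining the two points. Each term then has $x$ derivative $O(1/(d\eta))$. \hfill$\square$

\medskip
We have no pointwise control of $\partial_xu$, so we integrate (\ref{pde}) along its characteristics. In cases L and C2 the starting point is taken in the lower half of the range of $x$.

\begin{prop}\label{p3}
Let $K\ge2$, and suppose $\Lambda=\Lambda(x_0)$ exceeds a sufficiently large constant. Put $\eta_0=K/\rho(x_0)$. There is a point $x_\infty$, depending continuously on $x_0$, such that $|x_\infty-x_0|\le Cd\log\Lambda/\Lambda$ and
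\begin{equation}\label{char}
\big|u(x_\infty,\infty)-u(x_0,\eta_0)-I(x_\infty,\eta_0)\big|\le C\Big(\frac{\log^2K}K+\frac{\log^2\Lambda}\Lambda\Big).
\end{equation}
\end{prop}

\noindent{\it Proof.}\quad Solve $dx/d\eta=-v$ with $x(\eta_0)=x_0$. As long as $|x-x_0|\le d/2$, the quantities $\rho$ and $d$ change by bounded factors, and by (\ref{bds}) the displacement is at most $C\rho^{-1}\log\Lambda$. For $\Lambda$ large the curve therefore stays in this region. It has a limit $x_\infty$, continuous in $x_0$, and
$$
|x(\eta)-x_\infty|\le C\rho^{-1}\log(2+d/\eta)\,(1+\eta/d)^{-1/2}.
$$
Now integrate (\ref{pde}) along the curve. The error term contributes $O(\log^2K/K)$. By the last display and (\ref{bds}), replacing $x(\eta)$ by $x_\infty$ in $\partial_\eta I$ costs $O(\log^2\Lambda/\Lambda)$. \hfill$\square$

\subsection{The microscopic scale}
Call a sequence of pairs $(N,x_0)$ \emph{admissible} if $\Lambda\to\infty$ and the points $\rho(x_0)(y-x_0)$ converge in law to Sine$_\beta$. In case C2 we require the processes about $x_0$ and $-x_0$ to converge jointly to independent copies of Sine$_\beta$.

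\begin{prop}\label{p4}
There is a number $U_K$, depending only on $\beta,\nu,K$, such that $u(x_0,K/\rho(x_0))\to mU_K$ along every admissible sequence.
\end{prop}

\noindent{\it Proof.}\quad In this proof constants may depend on $K$. In the variable $t=\rho(y-x_0)$ the test function is $\nu/\pi$ times
$$
\arct\!\!\!\!\phantom{n}\text{an}\frac Kt=\frac{Kt}{t^2+R^2}+f_R(t),\qquad |f_R(t)|\le\frac{CR^2}{|t|^3}\quad(|t|\ge R\ge K).
$$
The centred statistic of the first term is $-(K/\rho)\Re\delta(x_0+iR/\rho)$. By Proposition \ref{p1} this is $O(1/R)$ in $L^1$. With $R'=R^2\le\Lambda$ we also have
$$
\Ex\sum_{|t|>R'}|t|^{-3}\le\frac{2\,\Ex|\Im W(x_0+iR'/\rho)|}{\rho R'^2}\le\frac C{R^4},
$$
and likewise for the equilibrium density.

Hence, up to $O(1/R)$ in $L^1$, $X_{x_0,K/\rho}$ is the centred statistic of $(\nu/\pi)f_R\,\chi_{|t|\le R^2}$. The centring tends to zero since $f_R$ is odd. The statistic converges in law to the same statistic of Sine$_\beta$. Letting $R\to\infty$, we see that $X_{x_0,K/\rho}$ has a limit law which does not depend on the case or the sequence. By reflection in case C1, this law is symmetric. In case C2 the two terms of $X$ are independent in the limit. Exponential moments converge by (\ref{subg}). \hfill$\square$

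\medskip
To produce admissible sequences we use the following known results.
\begin{itemize}
\item[(i)] In case G every sequence with $\Lambda\to\infty$, that is with $N^{1/6}d\to\infty$, is admissible \cite{VV}.
\item[(ii)] The circular ensemble at unit density converges to Sine$_\beta$ \cite{KS,Na}. The soft and hard edge scalings of Section 1 give limiting point processes \cite{RRV,RR}. None of these limits has a fixed atom.
\item[(iii)] Sine$_\beta$ is stationary, and has trivial tail $\sigma$-field \cite{AS}. It is therefore mixing.
\item[(iv)] For $a>\tau-1$ the hard edge process in the variable $\sqrt s/\pi$, viewed from a point $t$, converges to Sine$_\beta$ as $t\to\infty$ \cite{Ho}.
\end{itemize}
For the remaining values of $a$ a weaker statement will be enough.

\begin{prop}\label{p5}
For every $a>-1$ the convergence in (iv) holds along some sequence $t\to\infty$.
\end{prop}

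\noindent{\it Proof.}\quad Let $x_1=s_1/4N$ be the smallest Laguerre eigenvalue, so that $0\le x_j-x_1\le x_j$. The joint law of $s_1$ and the other eigenvalues is then at most $c_Ns_1^a\,ds_1$ times the Laguerre ensemble of size $N-1$ with parameter $a+\beta$. By the Selberg integral \cite[Ch.~4]{Fo10}, $c_N$ is a constant times $N^{-a}\Gamma(a+1+N\tau)/\Gamma(1+N\tau)$, which is bounded. Hence the hard edge process, with its first point deleted, has a density $D$ with respect to the hard edge process with parameter $a+\beta$. To the latter (iv) applies, and expectations below refer to it.

Let $F$ be a bounded continuous function of the configuration, with mean zero under Sine$_\beta$. Let $F_t$ be its value on the configuration viewed from $t$. Given $r$, by (iii) and (iv) we can choose $L$ so that, for all large $t$, the products of distinct members of $F_{t+L},\dots,F_{t+rL}$ have means at most $1/r$ in modulus. Then $\|\sum_j\pm F_{t+jL}\|_{L^2}=O(\sqrt r)$ for every choice of signs. Truncating $D$ and applying the Cauchy--Schwarz inequality shows that
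$$
\frac1r\sum_{j=1}^r\big|\Ex[DF_{t+jL}]\big|\to0\qquad(r\to\infty).
$$
This holds for finitely many $F$ at once, so some $j$ makes all the corresponding means small. A diagonal argument over a countable convergence determining family completes the proof. \hfill$\square$

\medskip
Thus every sequence with $N\to\infty$ is admissible in case C1. In cases L and C2 we get an admissible sequence by letting $\Lambda\to\infty$ along a suitable sequence, and letting $N$ grow sufficiently fast.

\subsection{Evaluation}
On the line put $x=2\sqrt M\cos\vartheta$, so that $\pi\rho=\sqrt M\sin\vartheta$. For $\eta/d\to0$ one has $\log\zeta=i\vartheta+(1+o(1))\eta/(2\pi\rho)$. Substituting in (\ref{I}), and treating the circle directly, gives $I=I_0+o(1)$ uniformly in $N$, where
\begin{equation}\label{I0}
I_0(x,\eta)=\begin{cases}
\gamma\log\dfrac{8\pi\rho\sin\vartheta}\eta+\dfrac{\nu(\tau-1)}{2\pi\tau}\Big(\vartheta-\dfrac\pi2\Big),&{\rm G},\\[8pt]
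\gamma\log\dfrac{8\pi\rho\sin\vartheta\cos\vartheta}\eta+\dfrac{\nu(\tau-1)}{2\pi\tau}\Big(\vartheta-\dfrac\pi2\Big)+\dfrac{\nu b\vartheta}{2\pi\tau},&{\rm L},\\[8pt]
\gamma\log(2/\eta),&{\rm C1},\\[2pt]
2\gamma\log(4\sin x/\eta),&{\rm C2}.
\end{cases}
\end{equation}

The Morris integral \cite[Ch.~4]{Fo10} states that in the circular ensemble
$$
\Ex\prod_y(1-e^{iy})^\lambda(1-e^{-iy})^{\lambda'}
=\prod_{j=0}^{N-1}\frac{\Gamma(1+j\tau)\,\Gamma(1+j\tau+\lambda+\lambda')}{\Gamma(1+j\tau+\lambda)\,\Gamma(1+j\tau+\lambda')},
\qquad\Re(\lambda+\lambda')>-1 .
$$
In case C1 it gives $u(x,\infty)=\log\G(\omega)+\gamma\log N+o(1)$. Comparison with Propositions \ref{p3} and \ref{p4} shows that
$$
U_K=\log\G(\omega)+\gamma\log(\pi K)+O(\log^2K/K).
$$
Inserting this in (\ref{char}), we conclude that in all four cases, along any admissible sequence,
\begin{equation}\label{key}
\limsup\Big|u(x_\infty,\infty)-m\log\G(\omega)-I_0\Big(x_\infty,\frac1{\pi\rho(x_\infty)}\Big)\Big|\le C\,\frac{\log^2K}K .
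\end{equation}

\noindent{\it Proof of Theorem \ref{t2}.}\quad In case G, $\Lambda$ is comparable to $N\sin^3\vartheta$. By continuity and the bound on $|x_\infty-x_0|$, every point with $\Lambda$ large is of the form $x_\infty$. So by (i), (\ref{key}) applies to the given sequence for each $K$. Let $K\to\infty$, and use (\ref{I0}) together with $\int_x^\infty\rho=N(\vartheta-\sin\vartheta\cos\vartheta)/\pi$. \hfill$\square$

\begin{prop}\label{p6}
In each of the three settings of Theorems \ref{t1} and \ref{t3}, $E(J;\xi)$ is entire in $\xi$. For imaginary $\omega$,
$$
\liminf_{s\to\infty}\big|\log E(J;\xi)-\log T(\omega)\big|=0 .
$$
\end{prop}

\noindent{\it Proof.}\quad Fix a large $s$. The soft edge corresponds to case G with $x=2\sqrt N-sN^{-1/6}$. The hard edge corresponds to case L with $x=(s/2N)^{1/2}$, and the bulk to case C2 with $x=\pi s/N$. In case G, $X$ at $\eta=\infty$ is $\nu$ times the count in $J$, centred by its equilibrium value. In the other two cases it is $-\nu$ times this.

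Take $K=2$ in (\ref{char}), and use (\ref{subg}) and (\ref{I0}). This bounds each exponential moment of the count uniformly in $N$ for large $s$, and so by monotonicity for every $s$. Hence the limiting generating function is entire. The finite $N$ generating functions converge to it, locally uniformly in $s$.

As $N\to\infty$ the equilibrium counts tend to $\Omega/2\pi$. After replacing $\nu$ by $-\nu$ in cases L and C2, (\ref{I0}) gives
$$
I_0(x,1/\pi\rho)\to m\gamma\log\ell+\nu(\bar n-\Omega/2\pi).
$$
Now apply (\ref{key}) along an admissible sequence in which $N$ grows fast enough for these limits to be attained with error $o(1)$. The lower limit in question is then at most $C\log^2K/K$, and $K$ is arbitrary. \hfill$\square$

\section{The expansion}
\subsection{Phase diffusions}
In each of the three settings the count in $J$ can be read off from a phase $\phi$ on $\mathbb R$. The phase starts at $0$ and has the time dependent generator
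\begin{equation}\label{gen}
\Omega\,\partial_\phi+A(\phi)\partial_\phi^2+B(\phi)\partial_\phi .
\end{equation}
Here $\Omega$ starts from the value given in Theorem \ref{t1} or \ref{t3}, and decays exponentially at unit rate. Below, $\mathsf b$ is a standard Brownian motion.

\smallskip
\emph{Soft edge.} By \cite{RRV} the count is the number of explosions of
$$
dp=(x-s-p^2)\,dx+\frac2{\sqrt\beta}\,d\mathsf b,\qquad p(0)=+\infty,
$$
where $p$ is restarted from $+\infty$ on reaching $-\infty$. For $x<s$ put $p=(s-x)^{1/2}\cot(\phi/2)$ and $\Omega=\frac43(s-x)^{3/2}$, and use $-\log\Omega$ as time. It\^o's formula gives
$$
A=\frac4{3\beta}(1-\cos\phi)^2,\qquad B=\frac{A'}2-\frac{\sin\phi}3 .
$$
At any such time the total count is $\lfloor\phi/2\pi\rfloor$ plus the number of later explosions.

\smallskip
\emph{Hard edge.} Let $a'=(a+1)/\tau-1$. By \cite{RR} and its erratum, the count is the number of zeros of
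$$
dp=\frac2{\sqrt\beta}\,p\,d\mathsf b+\Big(\Big(a'+\frac2\beta\Big)p-p^2-\frac s4e^{-x}\Big)dx,\qquad p(0)=+\infty,
$$
restarted in the same way. With $\Omega=2\sqrt s\,e^{-x/2}$ and $p=\frac14\Omega\cot(\phi/2)$ we find
$$
A=\frac4\beta\sin^2\phi,\qquad B=\frac{A'}2-(2a'+1)\sin\phi .
$$
The count is the limit of $\lfloor(\phi+\pi)/2\pi\rfloor$.

\smallskip
\emph{Bulk.} The stochastic sine equation of \cite{VV}, after rescaling time, has the generator (\ref{gen}) with
$$
A=\frac4\beta(1-\cos\phi),\qquad B=0 .
$$
The count is the limit of $\phi/2\pi$.

\smallskip
In each case $A\ge0$ and $B$ are trigonometric polynomials. Over a period $B$ has mean zero, and $A$ has mean $\kappa=m/\tau$.

Let $U(\Omega,\phi)$ be the expectation of $(1-\xi)^{\rm count}$ when the phase starts from $\phi$. Then
$$
E(J;\xi)=U(\Omega,0),\qquad U(\Omega,\phi+2\pi)=e^{2\pi i\omega}U(\Omega,\phi).
$$
The count is stochastically increasing in the starting phase. So by Proposition \ref{p6}, $U$ is locally bounded in $(\Omega,\phi,\omega)$ and entire in $\omega$. With $t=\log\Omega$, the Markov property gives the backward equation
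\begin{equation}\label{back}
\partial_tU=\Omega\,\partial_\phi U+A\,\partial_\phi^2U+B\,\partial_\phi U .
\end{equation}

This holds in the classical sense. Indeed, $A$ is the square of a real analytic function with isolated zeros, and at those zeros the Stratonovich drift $\Omega+B-A'/2$ equals $\Omega\ne0$. Thus H\"ormander's theorem \cite{Hor} applies, and bounds the derivatives of a solution locally in terms of its supremum. These bounds pass from smooth to Borel terminal data by bounded convergence. Hence $U$ is smooth, with derivatives bounded locally uniformly in $\omega$.

At the soft edge (\ref{back}) is the equation of \cite{BV}, with a different boundary condition. Fourier expansions of related bulk equations are used in \cite{LQVV} to study pair correlations.

\subsection{Formal solutions}
For $\mu\in\mathbb C$ we seek a formal solution of (\ref{back}) of the form
$$
Y_\mu=e^{i\mu(\phi+\Omega)}\,\Omega^{-\kappa\mu^2}\sum_{j\ge0}y_j(\phi)\,\Omega^{-j},\qquad y_0=1,
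$$
with each $y_j$ periodic. Substitution gives
\begin{equation}\label{rec}
-y_{j+1}'=\big[A(\partial_\phi+i\mu)^2+B(\partial_\phi+i\mu)+\kappa\mu^2+j\big]y_j .
\end{equation}
For $j=0$ the right hand side has mean zero. For $j\ge1$, adding a constant to $y_j$ changes that mean by $j$ times the constant. So there is exactly one choice of constant which makes $y_{j+1}$ periodic. The $y_j$ are thereby determined as trigonometric polynomials in $\phi$ and polynomials in $\mu$. We set $p_j(\mu)=y_j(0)$. For example, $p_1=-16i\mu^3/\beta^2$ in the bulk.

In the same way, the adjoint equation $\partial_tZ=\Omega Z'-(AZ)''+(BZ)'$ has a formal solution
$$
Z_\mu=e^{-i\mu(\phi+\Omega)}\,\Omega^{\kappa\mu^2}\sum_{j\ge0}z_j(\phi)\,\Omega^{-j},\qquad z_0=1 .
$$
From now on $Y_\mu$ and $Z_\mu$ denote these series truncated after $j=j_0$. They satisfy their equations up to $O(\Omega^{-j_0})$ times their prefactors.

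\subsection{Decay of the high modes}
The diffusion coefficient $A$ has zeros, but the fast rotation carries every point through the region where $A$ is positive. We exploit this through a modified energy, as in the theory of hypocoercivity \cite{Vi}. Norms are those of $L^2(0,2\pi)$ unless indicated, and $\hat f_k$ are Fourier coefficients. All estimates are uniform for $\omega$ in a compact set.

\begin{prop}\label{p7}
Let $f$ and $r$ be smooth and $2\pi$-periodic in $\phi$. Suppose that $e^{i\omega(\phi+\Omega)}f$ satisfies (\ref{back}) with $e^{i\omega(\phi+\Omega)}r$ added to the right hand side. Then
\begin{equation}\label{e0}
\frac d{dt}\|f\|^2\le-\int A|f'|^2+C\|f\|^2+C\|r\|^2 .
\end{equation}
Moreover, for each $R>0$ there are $k_0$ and a quadratic form $\mathcal E$ such that, for large $\Omega$, $\mathcal E$ is uniformly equivalent to $\|f\|_{H^1}^2$ and
\begin{equation}\label{e1}
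\frac{d\mathcal E}{dt}\le-(2R+1)\mathcal E+C_R\sum_{|k|\le k_0}|\hat f_k|^2+C_R\|r\|^2_{H^1}.
\end{equation}
\end{prop}

\noindent{\it Proof.}\quad Both $F=f$ and $F=f'$ satisfy an equation of the form
$$
\partial_tF=\Omega F'+(AF')'+\big(B_1+2i(\Re\omega)A\big)F'+r_1
$$
with $B_1$ real and smooth. For $F=f$ we have $\|r_1\|\le C\|f\|+\|r\|$, and for $F=f'$ we have $\|r_1\|\le C\|f\|_{H^1}+\|r'\|$.

Let $\chi(t,\phi)$ be periodic, with $\frac12\le\chi\le2$ and $|\chi'|,|\partial_t\chi|\le1$. In $\frac d{dt}\int\chi|F|^2$, integrate by parts the terms containing $\Omega$, $(AF')'$ and $B_1$. The remaining cross terms are $O(A|F'||F|)$, and can be absorbed in the dissipation. This gives
\begin{equation}\label{e2}
\frac d{dt}\int\chi|F|^2\le-\Omega\int\chi'|F|^2-\int\chi A|F'|^2+C\|F\|^2+C\|r_1\|^2 .
\end{equation}
The choice $\chi=1$, $F=f$ is (\ref{e0}).

Next take $F=f'$ and $\chi=1+\lambda\Omega^{-1}\int_0^\phi(\kappa-A)$, where $\lambda>0$ is a constant. This $\chi$ is periodic, and meets the above conditions for $\Omega$ large. Put $\mathcal E=\lambda\|f\|^2+\int\chi|f'|^2$. On adding $\lambda$ times (\ref{e0}) to (\ref{e2}), the terms $\int A|f'|^2$ cancel, and
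$$
\frac{d\mathcal E}{dt}\le-(\lambda\kappa-C)\|f'\|^2+C_\lambda\big(\|f\|^2+\|r\|_{H^1}^2\big),
$$
with $C$ independent of $\lambda$. Choose $\lambda$ so that $\lambda\kappa-C\ge4R+3$. Then use $\|f\|^2\le k_0^{-2}\|f'\|^2+2\pi\sum_{|k|\le k_0}|\hat f_k|^2$ with $k_0$ large. \hfill$\square$

\begin{prop}\label{p8}
There is an entire function $\mathcal C$ with the following property. For each $R>0$ and each compact set of $\omega$ there are $k_0,j_0$ such that, uniformly for $0\le\phi\le2\pi$,
\begin{equation}\label{Uexp}
U=\sum_{|k|\le k_0}\mathcal C(\omega+k)\,Y_{\omega+k}+O\big(|e^{i\omega\Omega}|\,\Omega^{-R}\big).
\end{equation}
\end{prop}

\noindent{\it Proof.}\quad Take $k_0$ from Proposition \ref{p7}. Below, $\mu$ and $\mu'$ range over $\omega+k$ with $|k|\le k_0$, and $C_0$ denotes exponents which do not depend on $j_0$. Write $(U,Z)=\frac1{2\pi}\int_0^{2\pi}UZ\,d\phi$.

By (\ref{e0}), $\|U\|=O(|e^{i\omega\Omega}|\Omega^{C_0})$. The product $UZ_\mu$ is periodic, so integration by parts gives $\frac d{dt}(U,Z_\mu)=O(\Omega^{C_0-j_0})$. For $j_0$ large it follows that
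$$
(U,Z_\mu)=\mathcal C(\mu)+O(\Omega^{C_0-j_0}),
$$
with a limit $\mathcal C(\mu)$ which does not depend on $j_0$. Since $U$ depends on $\omega$ only through $e^{2\pi i\mu}$, and the convergence is locally uniform, $\mathcal C$ is an entire function of $\mu$.

By the same argument $(Y_{\mu'},Z_\mu)$ converges, with error $O(\Omega^{C_0-j_0})$. For $\mu'=\mu$ the limit is $1$. Otherwise the pairing is $e^{i(\mu'-\mu)\Omega}$ times a complex power of $\Omega$ times a polynomial in $1/\Omega$. Such a function can converge only to $0$.

Define $f$ by
$$
e^{i\omega(\phi+\Omega)}f=U-\sum_\mu\mathcal C(\mu)Y_\mu .
$$
The pairing of the right hand side with each $Z_\mu$ is $O(\Omega^{C_0-j_0})$. As $z_0=1$, this says that
$$
\hat f_k=O(\|f\|/\Omega)+O(\Omega^{C_0-j_0}),\qquad|k|\le k_0 .
$$
Also $f$ satisfies the hypothesis of Proposition \ref{p7} with $\|r\|_{H^1}=O(\Omega^{C_0-j_0})$. For large $\Omega$, (\ref{e1}) therefore gives
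$$
\frac{d\mathcal E}{dt}\le-2R\,\mathcal E+O(\Omega^{2C_0-2j_0}).
$$
With $j_0>C_0+R$ we obtain $\|f\|_{H^1}=O(\Omega^{-R})$, which implies (\ref{Uexp}). \hfill$\square$

\medskip
\noindent{\it Proof of Theorems \ref{t1} and \ref{t3}.}\quad In each setting $\ell/\Omega$ and $\bar n-\Omega/2\pi$ are constants. Hence
$$
T(\mu)=\mathcal C_*(\mu)\,e^{i\mu\Omega}\,\Omega^{-\kappa\mu^2},
$$
where $\mathcal C_*$ is entire, independent of $s$, and positive on the imaginary axis.

Let $\omega$ be imaginary. Then $\Re(\omega+k)^2=\omega^2+k^2$, so (\ref{Uexp}) at $\phi=0$ shows that $E(J;\xi)/T(\omega)\to\mathcal C(\omega)/\mathcal C_*(\omega)$. By Proposition \ref{p6} this limit is $1$. The two entire functions agree on a line, and so coincide. With this, (\ref{Uexp}) at $\phi=0$ is (\ref{exp}). \hfill$\square$

\section{Cumulants, spacing probabilities and zeros}
In terms of $\sigma^2$, (\ref{T}) reads $T(\omega)=\G(\omega)^m\exp(2\pi i\omega\bar n-2\pi^2\sigma^2\omega^2)$.

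\medskip
\noindent{\it Proof of Corollary \ref{c1}.}\quad On $|\omega|\le1/4$, (\ref{exp}) gives $\log E(J;\xi)=\log T(\omega)+O(s^{-c})$. By Cauchy's formula this may be differentiated at $\omega=0$. The cumulants are the derivatives with respect to $2\pi i\omega$, and those of $\log\G$ are read off from (\ref{G}). \hfill$\square$

\medskip
\noindent{\it Proof of Corollary \ref{c2}.}\quad The point $\omega_0=(n-\bar n)/(2\pi i\sigma^2)$ stays in a compact part of the imaginary axis. We recover $E(n;J)$ by integrating $e^{-2\pi in\omega}E(J;\xi)$ over $\omega=\omega_0+t$, $|t|\le1/2$. By (\ref{exp}) this gives
$$
E(n;J)=e^{-(n-\bar n)^2/2\sigma^2}\Big(\int_{-1/2}^{1/2}\G(\omega_0+t)^m\,e^{-2\pi^2\sigma^2t^2}\,dt+O(s^{-c})\Big).
$$
Expand $\G^m$ about $\omega_0$, where it is bounded away from zero. The linear term integrates to zero, and the remainder is of relative order $\sigma^{-2}$. \hfill$\square$

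\medskip
\noindent{\it Proof of Corollary \ref{c3}.}\quad We may keep $\Im\omega$ bounded. For $|\Re\omega|\le1/4$ the term $T(\omega)$ dominates, and there are no zeros. For $|\Re\omega-1/2|\le1/3$ write $T(\omega)/T(\omega-1)=e^{i\Psi(\omega)}$. Then
$$
\frac{E(J;\xi)}{T(\omega-1)}=1+e^{i\Psi}+O\big(s^{-c}(1+|e^{i\Psi}|)\big).
$$
Here $\Psi'=4\pi^2i\sigma^2+O(1)$, so $\Psi$ is univalent on the rectangle for large $s$. As $\G$ is even and real on the real axis, $\Psi(\frac12+iy)$ is twice the left hand side of (\ref{slep}). Thus the zeros of $1+e^{i\Psi}$ are the points $\frac12+iy$ with $y$ a solution of (\ref{slep}).

By Rouch\'e's theorem in the variable $\Psi$, each of these points has exactly one zero of $E(J;\xi)$ within distance $O(s^{-c})$, and there are no other zeros. The zeros are invariant under $\xi\mapsto\bar\xi$, that is under $\omega\mapsto1-\bar\omega$. By uniqueness each lies on the line $\Re\omega=1/2$, where $\xi=1+e^{-2\pi y}$. \hfill$\square$

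\end{document}
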